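\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Cusp}{Cusp}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hG}{\widehat G}
\newcommand{\hM}{\widehat M}
\newcommand{\hH}{\widehat H}
\newcommand{\hL}{\widehat L}
\newcommand{\hT}{\widehat T}
\newcommand{\tW}{\widetilde W}
\newcommand{\sK}{\mathsf K}
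\newcommand{\tK}{\widetilde{\mathsf K}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ssc}{\mathrm{sc}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\Xnr}{X_{\mathrm{nr}}}

\title[Langlands parameters for all tame blocks]{Langlands parameters and the Kazhdan--Lusztig conjecture for all Bernstein blocks of tame $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a tamely split reductive $p$-adic group, and suppose that $p$ does not divide the order of its Weyl group. We construct a bijection between all irreducible smooth representations of $G$ and its enhanced Langlands parameters. There is no condition on the depth, the supercuspidal support, the center or the inner form. The bijection respects cuspidal support, temperedness and square-integrability. It is induced by isomorphisms of twisted graded Hecke algebras, and it satisfies the $p$-adic Kazhdan--Lusztig conjecture.

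The main step is a comparison of the $2$-cocycles on the stabilizers of cuspidal data, predicted by Aubert, Baum, Plymen and Solleveld. We compute the cocycles on both sides and find that they come from the same bicharacter.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $G$ be a connected reductive group over a nonarchimedean local field $F$, with residue field $k$ of order $q$ and characteristic $p$. An irreducible representation of $G(F)$ has a supercuspidal support. An enhanced Langlands parameter has a cuspidal support in the sense of Aubert--Moussaoui--Solleveld \cite{AMS1}. Aubert--Baum--Plymen--Solleveld (ABPS) proposed to build the local Langlands correspondence by matching first the supports and then the fibres over them \cite{ABPS}. A fibre depends on a stabilizer in a relative Weyl group, on certain points of reducibility, and on a $2$-cocycle of the stabilizer. For tame groups the first two are accessible through types. The cocycle can be nontrivial \cite{AFO}, and its comparison has been the obstacle.

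Mishra reduces this comparison to depth zero and takes the depth-zero statement as a hypothesis \cite{M1}. He obtains a correspondence for blocks whose reduced support is non-singular, where Solleveld--Xu supply the depth-zero input \cite{SX}. We carry out the comparison for every tame block.

For a Levi subgroup $M$, put $W(M)=N_G(M)(F)/M(F)$. Write $\Cusp(M)$ for the irreducible supercuspidal representations of $M(F)$ and $\Cusp^\vee(M)$ for its cuspidal enhanced parameters. Write $\Phi_{\rm e}(G)$ for the enhanced parameters of $G$ (see \S\ref{sec:data}).

\begin{theorem}\label{thm:main}
Suppose that $G$ splits over a tame extension and that $p\nmid|W_{\rm abs}(G)|$. There are bijections $\ell_M:\Cusp(M)\to\Cusp^\vee(M)$ and a bijection
\[
 \Irr(G(F))\xrightarrow{\ \sim\ }\Phi_{\rm e}(G),\qquad \pi\longmapsto(\varphi_\pi,\rho_\pi),
\]
with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
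\item The map $\ell_M$ is equivariant for unramified twists and for $W(M)$, and it matches the cocycles on the stabilizers. It takes the supercuspidal support of $\pi$ to the cuspidal support of $(\varphi_\pi,\rho_\pi)$.
\item The representation $\pi$ is tempered exactly when $\varphi_\pi$ is bounded. It is essentially square-integrable exactly when $\varphi_\pi$ is discrete.
\item The restriction of $\varphi_\pi$ to wild inertia is the parameter attached to $\pi$ by Dat--Fintzen \cite{DF}. In depth zero its restriction to inertia is given by the Deligne--Lusztig series of the type of $\pi$.
\item Let $t\in\Cusp(M)$ be unitary. Consider the representations of finite length whose supports are positive real twists of $t$. They form a category equivalent to the finite-dimensional modules with real weights over the geometric graded Hecke algebra of $\ell_M(t)$, or over its opposite.
\item Let $I(\pi')$ be the standard representation with Langlands quotient $\pi'$. The multiplicity of $\pi$ in $I(\pi')$ is zero unless $\varphi_\pi$ and $\varphi_{\pi'}$ have the same infinitesimal character. In that case they define orbits $O,O'$ on Vogan's variety, and the multiplicity equals that of the local system $\rho_{\pi'}$ in
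\[
 \bigoplus_i\mathcal H^i\IC(O,\rho_\pi)\big|_{O'} .
\]
\end{enumerate}
\end{theorem}

By (i), the maps $\ell_M$ identify the twisted extended quotients on the two sides, as conjectured in \cite[\S3]{ABPS}. In particular Bernstein blocks correspond, and $\pi$ is supercuspidal exactly when its enhanced parameter is cuspidal. Statement (v) is the $p$-adic Kazhdan--Lusztig conjecture \cite[Conjecture~8.11]{Vog}.

The correspondence depends on choices. We do not prove stability, endoscopic character identities or agreement with the Fargues--Scholze parameters. In positive depth we also leave open the normalization of a tame twist in the reduction.

The unipotent case is due to Lusztig, Feng--Opdam--Solleveld and Solleveld \cite{Lu4,FOS,S2}, and we use it. Kaletha treats non-singular supercuspidal representations \cite{K1,K2}. His comparison of two group extensions is the prototype of ours, and type $D_{2m}$ is exceptional there as well. Fujii studies the action of automorphisms on unipotent supercuspidal representations \cite{Fu}, which overlaps with our \S\ref{sec:unip}. Mishra has announced a bijection for tame supercuspidal representations when $p$ is large \cite{M2}. We do not use it. Aubert--Xu obtain block bijections under a hypothesis on cocycles \cite{AX}, and Solleveld showed that (v) follows from a matching of graded Hecke algebras \cite{S3}. Zhu proves a categorical correspondence in depth zero for unramified groups \cite{Zhu}.

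\subsection*{The two cocycles}
The computation is done for a group with simple derived group and connected center. We let the depth-zero characters $\chi$ of $G(F)$ act along with the Iwahori--Weyl group. The stabilizer of a cuspidal datum then consists of pairs $(w,\chi)$. On both sides its cocycle is
\[
 \bigl((w_1,\chi_1),(w_2,\chi_2)\bigr)\longmapsto\chi_1(\dot w_2),
\]
where $\dot w_2$ is the lift of the length-zero part of $w_2$ that preserves an affine pinning. Keeping the characters lets us pass to arbitrary groups by restriction, as Hiraga--Saito do for inner forms of $\SL_n$ \cite{HS}.

\subsection*{Outline of the proofs}
Section~\ref{sec:common} isolates the data to be compared and shows that they suffice. On the representation side we lift the stabilizer to elements preserving a pinning of the finite reductive quotient. A theorem of Cabanes--Sp\"ath shows that these elements contribute no cocycle. Their products involve a Tits cocycle, which we remove by taking square roots. The use of pinnings to rigidify monodromic data follows Lusztig--Yun \cite{LY}.

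On the parameter side we take a Fourier transform along the center of the centralizer of inertia. We then find commuting pinned elements that realize the twists, using minuscule weights and Kostant's cyclic element. The last part matches the points of reducibility, restricts to general groups and passes to positive depth.

\section{Twisted sets and marked orbits}\label{sec:common}

\subsection{Twisted sets}
A \emph{twisted $\Gamma$-set} is a semisimple $\C$-linear category with an action of $\Gamma$, whose simple objects have only scalar endomorphisms. For a simple object $x$, the pairs $(g,u)$ with $u:gx\xrightarrow{\sim}x$ form a central extension of the stabilizer $\Gamma_x$ by $\C^\times$. Its class is the \emph{multiplier} of $x$. Two twisted $\Gamma$-sets are equivalent exactly when some equivariant bijection of simple objects preserves multipliers. An equivalence can be modified on the orbit of $x$ by any character of $\Gamma_x$. An ordinary $\Gamma$-set has trivial multipliers. We write $\mathcal S(c)$ for the twist of $\mathcal S$ by a $2$-cocycle $c$ of $\Gamma$.

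If $N$ is normal in $\Gamma$, the simple $N$-equivariant objects form a twisted $\Gamma/N$-set $\Irr_N(\mathcal S)$. They are the $N$-orbits of pairs consisting of $x$ and a simple module for the twisted group algebra of $N_x$. This operation can be done in stages. We use Clifford theory in the following form. Let $B\subset A$ be normal with abelian quotient, and suppose that irreducible representations of $A$ restrict with finite length. Then $\Irr(B)=\Irr_{(A/B)^\vee}(\Irr(A))$, compatibly with automorphisms.

A central extension by $\C^\times$ splits exactly when $\C^\times$ meets its commutator subgroup trivially. Hence an extension of $\langle\gamma\rangle B$ splits if it splits over $B$ and the lifts of $\gamma$ are central.

\begin{lemma}[Square roots]\label{lem:sqrt}
Let $\Gamma$ act on a real affine space, preserving a locally finite set of hyperplanes, and let $y$ lie on none of them. Let $\epsilon$ be an invariant function from the hyperplanes to $\C^\times$. The cocycle
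\[
 (g,g')\longmapsto\prod\{\epsilon(\fh):\fh\text{ separates $gy$ from both $y$ and $gg'y$}\}
\]
is a coboundary.
\end{lemma}
\begin{proof}
Fix a square root of each value of $\epsilon$. Let $b(g)$ be the product of $\sqrt{\epsilon(\fh)}$ over the hyperplanes separating $y$ from $gy$. The cocycle is $b(g)b(g')b(gg')^{-1}$.
\end{proof}

\subsection{Cuspidal data}\label{sec:data}
Fix a character $\zeta$ of $Z(\hG_\ssc)$ that extends the Kottwitz character of the inner form $G$. Let $\hM_c$ be the preimage of $\hM$ in $\hG_\ssc$. For $\varphi:W_F\times\SL_2(\C)\to{}^LM$, let $S_\varphi$ consist of the $g\in\hM_c$ such that $g\varphi g^{-1}$ is $Z(\hG)$-conjugate to $\varphi$. An enhancement is an irreducible representation $\rho$ of $\pi_0(S_\varphi)$ on which $Z(\hG_\ssc)$ acts by $\zeta$. For $M=G$ this defines the set $\Phi_{\rm e}(G)$ of \cite{ABPS,AMS1}.

Let $C_\varphi$ be the connected centralizer of $\varphi(W_F)$ in $\hG_\ssc$. The pair $(\varphi,\rho)$ is cuspidal if $\varphi$ is discrete in ${}^LM$ and $\rho$ gives cuspidal local systems on the unipotent class of $\varphi$ in $C_\varphi\cap\hM_c$. We identify $(\varphi,\rho)$ with the $\hM_c$-equivariant local system with stalk $\rho^\vee$ on its orbit of parameters modulo $Z(\hG)$. Then $\Cusp(M)$ and $\Cusp^\vee(M)$ are twisted $W(M)$-sets. The cocycles in Theorem~\ref{thm:main}(i) are their multipliers.

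Put $\fa=X_*(A_M)\otimes\R$, where $A_M$ is the split center of $M$. The group $W(M)$ acts faithfully on $\fa$. An element $\nu\in\fa^*\otimes\C$ gives an unramified twist $t\mapsto t_\nu$. To each cuspidal datum $t$ we attach a finite set $R_t\subset\fa$, its \emph{marking}.
\begin{itemize}[leftmargin=*]
\item For $t\in\Cusp(M)$, it consists of the real multiples $r$ of coroots $\alpha^\vee$ such that $s_\alpha$ fixes $t$ and such that $t_\nu$ induces reducibly to the rank-one Levi $M_\alpha$ for real $\nu$ with $r(\nu)=1$.
\item For $t=(\varphi,\rho)$, it consists of the vectors $2\alpha/(c(\alpha)\log q)$. Here $\alpha$ is a reduced root of $C_\varphi$ relative to its Levi $C_\varphi\cap\hM_c$, and $c(\alpha)>0$ is Lusztig's parameter for the cuspidal local system.
\end{itemize}

\begin{definition}
A \emph{marked orbit} is an orbit $\mathscr O$ of cuspidal data under unramified twists, with the action of its stabilizer $W_{\mathscr O}\subset\GL(\fa)$, its multipliers and its markings. An isomorphism of marked orbits with the same $\fa$ is a bijection that is equivariant for $\fa^*\otimes\C$ and $W_{\mathscr O}$ and preserves multipliers and markings.
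\end{definition}

\subsection{From marked orbits to blocks}
The next statement holds for all $G$ and $p$.

\begin{proposition}\label{prop:blocks}
Suppose that $\mathscr O\subset\Cusp(M)$ and $\mathscr O^\vee\subset\Cusp^\vee(M)$ are isomorphic marked orbits. Then the corresponding blocks are in a bijection that satisfies \textup{(i), (ii), (iv)} and \textup{(v)} of Theorem~\ref{thm:main}.
\end{proposition}
\begin{proof}
Each datum has a real part in $\fa^*$, which vanishes when the datum is unitary or bounded. The isomorphism shifts real parts by a constant $\nu_0$, fixed by $W_{\mathscr O}$. The positive character $\nu_0$ extends to the preimage of $W_{\mathscr O}$ in $N_G(M)(F)$. Twisting by it therefore preserves multipliers and markings, and we may assume $\nu_0=0$.

Let $t$ be unitary. Write $W_t=W(R_t)\rtimes\mathfrak R_t$, where $\mathfrak R_t$ preserves a positive system. For a cocycle $\natural$ of $\mathfrak R_t$, let $\mathbb H(t,\natural)$ be generated by the polynomials $P$ on $\fa^*\otimes\C$ and by $\C[W_t,\natural]$. The group $\mathfrak R_t$ acts linearly, and for simple $r\in R_t$ we impose
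\[
 P\,s_r-s_r\,s_r(P)=(P-s_r(P))/r .
\]
By \cite[Theorems~B and~C]{S1}, the representations in (iv) are equivalent to the finite-dimensional modules with real weights over such an algebra. The support $t_\nu$ corresponds to the central character $W_t\nu$. The equivalence respects parabolic induction and temperedness. Essentially square-integrable representations correspond to essentially discrete series modules, and occur only when $R_t$ has full rank in the coroots of $(G,M)$.

We identify $\natural$ (compare \cite[\S2]{Art}). Up to a function that is regular and nonzero at $t$, the element $w\in\mathfrak R_t$ of this algebra is a standard intertwining operator, followed by translation by a representative of $w$ and an isomorphism $wt\to t$. A product of two standard operators differs from a standard operator by the rank-one $\mu$-functions of the walls crossed twice. These are finite and nonzero at $t$, because $\mathfrak R_t$ crosses no wall of $R_t$. By Lemma~\ref{lem:sqrt} they contribute a coboundary. So $\natural$ is the multiplier of $t$ or its inverse.

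Let $t^\vee$ be the image of $t$. By \cite[Theorem~3.8]{AMS3}, the enhanced parameters with support $t^\vee_\nu$, for $\nu$ real, correspond to the simple modules with central character $W_t\nu$ of an algebra $\mathbb H(t^\vee,\natural^\vee)$. Bounded parameters correspond to tempered modules. Discrete parameters correspond to essentially discrete series modules, with the same rank condition. The cocycle $\natural^\vee$ is defined by choosing isomorphisms between the cuspidal local system and its translates \cite[\S\S4--5]{AMS1}. So it is the multiplier of $t^\vee$ or its inverse.

Fixing polynomials and inverting group elements gives an anti-isomorphism from $\mathbb H(t,\natural)$ to $\mathbb H(t,\natural^{-1})$. The two algebras are thus isomorphic or anti-isomorphic. Linear duality preserves weights, and it preserves classes of standard modules in the Grothendieck group. Choosing one $t$ in each $W_{\mathscr O}$-orbit of unitary data gives (i), (ii) and (iv). Solleveld proves in \cite[\S5]{S3} that (v) holds for a correspondence induced by such a matching of graded Hecke algebras.
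\end{proof}

This proof is unchanged if all multipliers on one side are inverted. The sign convention in the Kottwitz isomorphism is therefore immaterial, since $\rho\mapsto\rho^\vee$ inverts both $\zeta$ and the multipliers.

\part{Tame Bernstein blocks}

\section{Hecke algebras of types}\label{sec:types}
Let $(K,\varrho)$ be a depth-zero type or a twisted Kim--Yu type, as in \cite{AFMO1,AFMO2}, covering a type $(K_M,\varrho_M)$ of $M$. Those papers attach to it a group $\cW$, the normalizer of $(K_M,\varrho_M)$ in $N_G(M)(F)$ modulo $K_M$. It acts on an affine space $\mathbb A$ over $\fa$. It contains a normal affine reflection group $W_\aff$ with parameters $q_s>1$. The Hecke algebra of the type is the crossed product of $\mathcal H(W_\aff,q)$ with a twisted group algebra of the stabilizer of a chamber \cite[Theorem~5.3.6]{AFMO1}.

The intertwiners of $\varrho_M$ form a central extension of $\cW$, and the twist in the crossed product is its restriction. The quadratic relations single out an intertwiner for each simple reflection. After positive rescaling these define a splitting of the extension over $W_\aff$ \cite[\S5]{M1}. This splitting is canonical. It is therefore preserved by conjugation and by twisting with characters of $G(F)$.

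Let $\Gamma_M\subset\cW$ be the part coming from $M(F)$, and let $Q\subset\Gamma_M$ be the translation lattice of $W_\aff$. For each direction of walls choose adjacent parallel reflections $s_0,s_1$ with parameters $q_0\geq q_1$. Put $\lambda=s_0s_1\in Q$. These elements generate $Q$.

\begin{lemma}\label{lem:types}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item The supercuspidal representations containing $\varrho_M$ form the twisted $\cW/\Gamma_M$-set $\Irr_{\Gamma_M}(\varrho_M)$. The group $\cW/\Gamma_M$ contains the stabilizers in $W(M)$ of their unramified orbits.
\item Through the splitting, $\lambda$ acts on such a representation $t$ by a scalar $t(\lambda)$. The marking $R_t$ consists of the vectors
\begin{equation}\label{eq:pattern}
 \pm\frac{2\lambda}{\log(q_0q_1)}\ \text{ if }t(\lambda)=1,\qquad
 \pm\frac{2\lambda}{\log(q_0/q_1)}\ \text{ if }t(\lambda)=-1\text{ and }q_0>q_1 .
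\end{equation}
\item A twisted Kim--Yu type for $G$ and its depth-zero type for the twisted Levi $G^0$ have isomorphic marked orbits.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is compact induction together with the description of inertial normalizers in \cite[\S\S5 and~7]{M1}.

For (b), the group $\Gamma_M$ is abelian and preserves the splitting, so $Q$ acts by scalars. Parabolic induction corresponds to induction of modules along an embedding of Hecke algebras \cite{BK}. For $M_\alpha$ this embedding sends the positive one of $\lambda^{\pm1}$ to a positive multiple of the product of the generators for $s_0$ and $s_1$. The principal series of the resulting rank-one affine Hecke algebra is reducible exactly at the points $(q_0q_1)^{\pm1/2}$ and $-(q_0/q_1)^{\pm1/2}$. This gives \eqref{eq:pattern}.

By \cite[Theorem~4.3.11]{AFMO2}, the two types in (c) have the same $\cW$, $W_\aff$, parameters and twist. So their central extensions with splitting are isomorphic. By (a) and (b), these data determine the marked orbits.
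\end{proof}

\section{Depth-zero cuspidal data for a simple group}\label{sec:rep}
From now on $G$ is as in Theorem~\ref{thm:main}. In \S\S\ref{sec:rep}--\ref{sec:simple} we also assume that $G_\der$ is absolutely simple and simply connected, and that the center $Z$ is a tame induced torus. If $G_\der$ is an inner form of a split group, we take $Z$ split.

\subsection{Characters and affine roots}
Let $\tau$ generate tame inertia. Let $\sigma$ be the arithmetic Frobenius and $\Fr$ a geometric Frobenius. We normalize reciprocity so that $\Fr$ gives a uniformizer $\varpi$.

Let $T$ be a minimal Levi of the quasi-split form $G^*$. It is induced over the completion $\breve F$ of the maximal unramified extension. So $X=X_*(T)_{I_F}=X^*(\hT^\tau)$ is a lattice. The Iwahori--Weyl group is $\tW=X\rtimes W_0$, where $W_0=W_{\rm abs}(G)^\tau$ and the origin is the point given by a pinning of $G^*$. Let $\kappa:\tW\to\pi_1(G)_{I_F}$ be the Kottwitz map. Let $\mathsf T$ and $\mathsf Z$ be the reductive quotients of $T$ and $Z$.

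Let $\Theta$ be the group of geometric characters of $\mathsf T$. We identify it with the elements of order prime to $p$ in the coinvariants $\hT_\tau$, compatibly with the correspondence for tori. For $\gamma\in\tW\sigma$, the characters of the finite torus $\mathsf T^\gamma$ are the $\theta\in\Theta$ fixed by $\gamma$. Given $\theta$, choose $s\in\hT$ representing it. Put $\hH=Z_{\hG}(s\tau)$, with root system $\Phi_\theta\subset X$.

\begin{lemma}\label{lem:roots}
The group $\hH$ is connected, and the stabilizer of $\theta$ in $W_0$ is $W(\hH)$. The reflections in the affine roots $a$ with $\theta\circ a^\vee=1$ generate $W_\theta=\Z\Phi_\theta\rtimes W(\hH)$. The same holds for Levi subgroups of $G$.
\end{lemma}
\begin{proof}
The derived group of $\hG$ is simply connected and its cocenter is induced. The same is true of its Levi subgroups. So the first assertion is Steinberg's connectedness theorem.

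Let $O$ be an inertia orbit of coroots, with sum $\Sigma O$ and common image $\bar\alpha\in X$. Put $y=(\Sigma O)(s)$. Suppose first that no two elements of $O$ add up to a coroot. Then $\bar\alpha\in\Phi_\theta$ exactly when $y=1$, and the affine roots in this direction have coroot $\pm\Sigma O$. Otherwise $O=\{\alpha,\alpha'\}$ with $\alpha+\alpha'$ a coroot. Then $\bar\alpha\in\Phi_\theta$ if $y=1$, and $2\bar\alpha\in\Phi_\theta$ if $y=-1$. The coroots of successive affine roots alternate between $2\Sigma O$ and $\Sigma O$, with the first at the origin. In both cases the reflections generate the stated group.
\end{proof}

Let $\fX=H^1(W_F/P_F,Z(\hG))$ be the group of depth-zero characters of $(G/G_\der)(F)$. Let $\fX_{\rm wr}$ be the subgroup of characters that factor through $\pi_1(G)_{I_F}^\sigma$.

\subsection{Pinned lifts}
Fix a $\sigma$-stable alcove. Choose a $\sigma$-stable affine pinning $e=(e_a)$, that is, a nonzero vector in the root line $V_a$ of each simple affine root. Let $\dot\Omega$ be the subgroup of $N(T)(\breve F)/T(\breve F)_{0+}$ that preserves the alcove and $e$.

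\begin{lemma}\label{lem:pinned}
The group $\dot\Omega$ is abelian and is an extension of $\pi_1(G)_{I_F}$ by $\mathsf Z(\bar k)$. If $G^*$ is split of type $D_{2m}$, we can choose $e$ so that every element of $\dot\Omega^\sigma$ has a representative in $\lambda(\varpi)Z(F)G_\der(F)$ for some $\lambda\in X$.
\end{lemma}
\begin{proof}
The gradients of the simple affine roots generate the character group of $\mathsf T/\mathsf Z$. Let $\sum m_aa$ be their primitive relation, and put $\Pi=\prod t_a^{m_a}$ on $V=\bigoplus V_a$. The nonzero level sets of $\Pi$ are torsors under $\mathsf T/\mathsf Z$. So we must show that the stabilizer $N$ of the alcove preserves $\Pi$. We may assume that the alcove has a nontrivial symmetry in $\tW$.

The point at which all simple affine roots are equal becomes hyperspecial over a tame extension. By \cite[Theorem~4.1]{RY}, $V$ is a graded piece of the Lie algebra of the resulting reductive quotient. The connected group of degree zero is $\mathsf T$, and $N$ acts by inner automorphisms. The orbit of $e$ is closed, so $e$ is not nilpotent \cite{Lev}. Hence some basic invariant polynomial is nonzero on $V$. Its restriction is a multiple of a power of $\Pi$.

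The sum $\sum m_a$ is the Coxeter number if $G$ splits over $\breve F$. It is $2n-1$ and $n$ for the ramified forms of $A_{2n-1}$ and $D_n$. In each case all basic degrees are less than $2\sum m_a$. The power is therefore one, and $N$ preserves $\Pi$.

The group $\dot\Omega$ is cyclic modulo central elements, hence abelian, except in unramified type $D_n$ with $n$ even. In that case use the quadratic form $\sum a_ia_{-i}$ on a basis $v_{\pm1},\dots,v_{\pm n}$, and the vectors
\[
 e_i=E_{i,i+1}-E_{-i-1,-i}\ (0<i<n),\quad e_n=E_{n-1,-n}-E_{n,1-n},\quad e_0=\varpi(E_{-1,2}-E_{-2,1}).
\]
Let $g_1$ be the product of the reflections in $u=v_n-v_{-n}$ and $u'=v_1-\varpi v_{-1}$. Define the similitude $g_2$ by
\[
 g_2v_i=(-1)^i\varpi\,v_{-(n+1-i)},\qquad g_2v_{-i}=(-1)^iv_{n+1-i}\qquad(i>0).
\]
Then $g_1$ exchanges $e_0$ with $e_1$ and $e_{n-1}$ with $e_n$, and $g_2$ sends $e_i$ to $e_{n-i}$. We have $g_2u=-u'$ and $g_2u'=\varpi u$. So $g_2$ fixes $uu'$ in the even Clifford algebra, and the lifts of $g_1$ and $g_2$ commute.

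The spinor norm of $g_1$ is $\varpi$. The element $g_2$ is the product of the value at $\varpi$ of a cocharacter with Tits lifts of $n/2$ orthogonal reflections. This proves the last assertion.
\end{proof}

By Lang's theorem $\dot\Omega^\sigma$ maps onto $\pi_1(G)^\sigma_{I_F}$. Choose $b\in\pi_1(G)=X^*(Z(\hG))$ extending $\zeta$. We realize $G$ with Frobenius $\dot b\sigma$, where $\dot b\in\dot\Omega$ lies over $b$. Since $\dot\Omega$ is abelian, this Frobenius fixes $e$ and $\dot\Omega^\sigma$. Let $\chi\in\fX$ be trivial on $Z(F)_0$, and let $w\in\tW$ have $\sigma$-fixed image under $\kappa$. Put
\[
 \langle\chi,w\rangle=\chi(\dot w),\qquad \dot w\in\dot\Omega^\sigma,\quad\kappa(\dot w)=\kappa(w).
\]
This pairing is bimultiplicative and independent of the inner form.

The pinning gives Tits lifts in $G_\der$ of the elements of the affine Weyl group. For Frobenius-fixed $w\in\tW$, let $n_w$ be the Tits lift of its affine part times $\dot w$. It is rational, and $n_we_a=e_{wa}$ whenever $a$ and $wa$ are simple. As in \cite[Lemma~2.1.A]{LS}, the braid relations give
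\begin{equation}\label{eq:tits}
 n_vn_w=z_0(v,w)\prod_a a^\vee(-1)\cdot n_{vw}.
\end{equation}
The product is over the $a>0$ with $v^{-1}a<0$ and $(vw)^{-1}a>0$. The factor $z_0$ comes from a symmetric cocycle of $\pi_1(G)^\sigma_{I_F}$ with values in $\mathsf Z(k)$.

\subsection{Finite reductive groups}
\begin{lemma}\label{lem:finite}
Let $\tK$ be a pinned connected reductive $k$-group with connected center. Let $\Gamma$ be the semidirect product of its pinned automorphisms with the characters of $\tK(k)$ that are trivial on the image of $\tK_\ssc(k)$. Then all multipliers of the twisted $\Gamma$-set $\Irr(\tK(k))$ are trivial.
\end{lemma}
\begin{proof}
We use condition $A(\infty)$, which holds for every simple simply connected group \cite[2.17--2.18]{CS2}. It gives a set of representatives for the orbits of diagonal automorphisms on irreducible characters. This set is stable under graph and field automorphisms, and each member extends to its stabilizer in the group of these automorphisms. Taking products and tensor induction gives such a set for $\tK_\ssc(k)$ and its pinned automorphisms.

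The restriction of an irreducible $\tilde\varrho$ to $\tK_\ssc(k)$ is a single diagonal orbit, without multiplicities \cite{Lu3}. So it contains exactly one representative $\varrho_0$. Every intertwiner for the stabilizer of $\tilde\varrho$ preserves the subspace $\varrho_0$. The multiplier of $\tilde\varrho$ is thus pulled back from that of $\varrho_0$, which is trivial.
\end{proof}

\subsection{The multiplier}
Fix a Levi subgroup $M$ of $G$. It is an inner form of a standard Levi of $G^*$, with Weyl group $W_M\subset W_0$. Put $\tW_M=X\rtimes W_M$, and let $N_M\subset W_0$ be the preimage of $W(M)$. Let $b_M\in\pi_1(M)_{W_F}$ be the class over $b$ whose Newton point is central in $G$.

For $\theta\in\Theta$ put $\hL=Z_{\hM}(s\tau)$, with root system $\Psi$, and put $\pi_1(L)=X/\Z\Psi$. Fix a positive system in $\Psi$ and the corresponding alcove of $\Z\Psi\rtimes W(\hL)$.

\begin{definition}
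An \emph{elliptic pair} $(\theta,\gamma)$ consists of $\theta\in\Theta$ and an element $\gamma\in\tW_M\sigma$ over $b_M$ that fixes $\theta$ and preserves this alcove. We require that the vectors fixed by both $W(\hL)$ and $\gamma$ be exactly those of $\fa$.
\end{definition}

Modulo $\Z\Psi\rtimes W(\hL)$ we write $\gamma=(\omega,\bar\gamma)$, where $\omega\in\pi_1(L)$ and $\bar\gamma\in W_M\sigma$ preserves the positive system. We write $\sigma$ also for the action of $\bar\gamma$. Let $\cN$ be the group of $(w,\chi)\in(X\rtimes N_M)\times\fX$ such that $w$ preserves the alcove, commutes with $\gamma$, and satisfies $\chi\cdot w\theta=\theta$. With $w=(\mu,\bar w)$, commutation means that $\bar w$ commutes with $\bar\gamma$ and
\begin{equation}\label{eq:commute}
 \mu+\bar w\omega=\omega+\sigma\mu .
\end{equation}
By Lemma~\ref{lem:roots}, $\Lambda=\cN\cap\tW_M$ equals $\pi_1(L)^\sigma$. The quotient $\cN/\Lambda$ is the stabilizer in $W(M)\times\fX$ of the $\tW_M$-class of the pair. For $(w,\chi)\in\cN$ the character $\chi$ is trivial on $Z(F)_0$. We can therefore define a cocycle of $\cN$ by
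\[
 h\bigl((w_1,\chi_1),(w_2,\chi_2)\bigr)=\langle\chi_1,w_2\rangle .
\]

Let $\cU$ be the $\cN$-set of pairs $(J,\upsilon)$. Here $J$ is maximal among the $\gamma$-stable sets of walls of the alcove that generate a finite group $W_J$. The symbol $\upsilon$ denotes a cuspidal unipotent character of a finite reductive group with Weyl group $W_J$ and Frobenius action $\gamma$. The set of such characters depends only on $(W_J,\gamma)$. Automorphisms act on it only by permuting simple factors.

\begin{proposition}\label{prop:rep}
As a twisted $W(M)\times\fX$-set, the depth-zero part of $\Cusp(M)$ is the disjoint union, over the orbits of elliptic pairs, of the sets induced from $\Irr_\Lambda(\cU(h))$. Twisting by an unramified character $\nu$ of $M(F)$ multiplies the action of $(w,\chi)\in\cN$, for $w\in\tW_M$, by $\nu(w)$.
\end{proposition}
\begin{proof}
Consider the pairs $(x,\varrho)$, where $x$ is a vertex of the reduced building of $M(F)$ and $\varrho$ is a cuspidal representation of $\sK(k)=M(F)_{x,0}/M(F)_{x,0+}$. By \cite{MP}, the depth-zero part of $\Cusp(M)$ consists of the simple $M(F)$-equivariant objects of this twisted set. The assertion about $\nu$ is clear in this description.

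Fix $x$. Let $\tK=(\sK\times\mathsf T_\sK)/Z(\sK)$, where $\mathsf T_\sK$ is the universal Cartan. Its center is connected, and automorphisms of $\sK$ extend to it. We recover the $\varrho$ from the cuspidal representations $\tilde\varrho$ of $\tK(k)$ by Clifford theory. So consider the triples $(n,\chi,\tilde\chi)$, where $n\in N_G(M)(F)$ fixes $x$, $\chi\in\fX$, and $\tilde\chi$ is a character of $\tK(k)$ extending $\chi$. We take them modulo $M(F)_{x,0}$. It suffices to find the orbits of these triples on the $\tilde\varrho$, their stabilizers and their multipliers.

\emph{Orbits and stabilizers.} The Jordan decomposition for $\tK$ is compatible with twists and automorphisms \cite[Theorem~7.1]{DM}, \cite[Theorem~3.1]{CS1}. It parametrizes the $\tilde\varrho$ by classes of triples $(\tilde\theta,\gamma,\upsilon)$ under the Weyl group of $\sK$. Here $\tilde\theta$ is a $\gamma$-fixed geometric character of the maximal torus of $\tK$. Its stabilizer is the reflection group $W_J$ generated by the reflections of $W_\theta$ in that Weyl group. The element $\gamma$ preserves $J$. Cuspidality says that $\upsilon$ is cuspidal and that $x$ is the only point of the reduced apartment fixed by $W_J$ and $\gamma$.

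Dividing by the characters of $\tK(k)/\sK(k)$ replaces $\tilde\theta$ by its restriction $\theta$. After conjugation by $\tW_M$ we get an elliptic pair and an element $(J,\upsilon)\in\cU$. Conversely $(J,\upsilon)$ determines $x$ as its fixed point.

For a triple fixing $\tilde\varrho$, the class of $n$ has a unique representative $w$ that commutes with $\gamma$, preserves $J$, and satisfies $\tilde\chi\cdot w\tilde\theta=\tilde\theta$. This equation determines $\tilde\chi$ from $(w,\chi)$. So the stabilizer of $\tilde\varrho$ is the stabilizer $\cN_{J,\upsilon}$ of $(J,\upsilon)$.

\emph{Multipliers.} After conjugation, a generic point $y$ of $\mathbb A=x+\fa$ lies in the closure of the fixed alcove of $G$. Then $\sK$ is the reductive quotient at $y$, and $e$ gives it a pinning. For $\delta=(w,\chi)\in\cN_{J,\upsilon}$, let $w'$ be the element that differs from $w$ by the Weyl group of $\sK$ and preserves its simple roots. Then $n_\delta=n_{w'}$ preserves the pinning. By Lemma~\ref{lem:finite} there are isomorphisms $A_\delta:(n_\delta\tilde\varrho)\otimes\tilde\chi\to\tilde\varrho$ with $A_{\delta_1}A_{\delta_2}=A_{\delta_1\delta_2}$.

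The central extension that defines the multiplier has the product
\[
 (n_1,\chi_1,A_1)(n_2,\chi_2,A_2)=(n_1n_2,\ \chi_1\chi_2,\ \chi_1(n_2)A_1A_2),
\]
and is taken modulo the elements $(g,1,\tilde\varrho(g))$ with $g\in\sK(k)$. The factor $\chi_1(n_2)$ is the isomorphism that commutes conjugation with twisting. The multiplier is therefore $\chi_1(n_{\delta_2})$ divided by the value of the central character $\xi$ of $\tilde\varrho$ on the factor in \eqref{eq:tits}.

Tits lifts lie in $G_\der(F)$, so $\chi_1(n_{\delta_2})=h(\delta_1,\delta_2)$. The term $\xi(z_0)$ is pulled back from a symmetric cocycle of an abelian group, and is a coboundary.

Group the remaining affine roots by the hyperplane $\fh$ that they cut out in $\mathbb A$. The roots that vanish on $\fh$ and are positive on one side form a set stable under Frobenius and the Weyl group of $\sK$. So the product $z_\fh$ of their $a^\vee(-1)$ lies in $Z(\sK)(k)$. It has order at most two and does not depend on the side. It also comes from $G_\der(F)$, where every $\chi$ is trivial. Hence $\fh\mapsto\xi(z_\fh)$ is invariant under $\cN_{J,\upsilon}$. Lemma~\ref{lem:sqrt} shows that this term is a coboundary too.
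\end{proof}

We record the reflection group of the resulting types. Let $W(J)$ consist of the elements of $W_\theta$ that commute with $\gamma$ and preserve $J$. It is normal in $\cN_{J,\upsilon}$. By \cite[\S1]{Lu4} it is an affine reflection group on $\mathbb A$. It is the Coxeter group of the unipotent Hecke algebra of $(J,\upsilon)$. By \cite[Theorem~8.6]{Lu1} and \cite[Theorem~4.4.1]{Oh}, it is also the group $W_\aff$ of \S\ref{sec:types} for every constituent $\varrho$ of $\tilde\varrho$, with the same parameters.

\part{Enhanced Langlands parameters}

\section{Cuspidal unipotent parameters}\label{sec:unip}
Let $\hL$ be a pinned connected reductive group, and let $f_0$ be an element of an extension of $\hL$ that acts by a pinned automorphism $\sigma^{-1}$. Let $\widetilde Y$ be the set of pairs $(f,u)$, where $f\in\hL f_0$ is semisimple and $u:\SL_2\to\hL$ is centralized by $f$. Put $Y=\widetilde Y/Z(\hL)$, where the center acts by translation on $f$.

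For $\mu\in X^*(Z(\hL))$, let $\cL_\mu$ be the line bundle on $Y$ of functions on $\widetilde Y$ with $P(zf,u)=\mu(z)P(f,u)$. It is $\hL$-equivariant, and $Z(\hL)$ acts on it by $\sigma\mu-\mu$.

Fix $\omega\in X^*(Z(\hL))$. Let $\cG$ be the category of equivariant bundles on orbits of $Y$ that satisfy two conditions. The center acts by $-\omega$, and the restriction to $\hL_\ssc$ is the local system of a cuspidal enhanced parameter. Restriction identifies $\cG$ with the same category for $\hL_\ssc$. The group $\Lambda=X^*(Z(\hL))^\sigma$ acts on $\cG$ by tensoring with the $\cL_\lambda$.

\begin{lemma}[Fourier transform along the center]\label{lem:fourier}
The simple cuspidal equivariant bundles on $\widetilde Y$ on which $Z(\hL)^\sigma$ acts by $-\omega$ form $\Irr_\Lambda(\cG)$. Translation by $z\in Z(\hL)$ multiplies the action of $\lambda$ by $\lambda(z)$.
\end{lemma}
\begin{proof}
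A sheaf on $\widetilde Y$ is a module over the algebra $\bigoplus_\mu\cL_\mu$ on $Y$. The action of $Z(\hL)$ grades this module by the characters that agree with $-\omega$ on $Z(\hL)^\sigma$. Multiplication by $\cL_\mu$ shifts the degree by $\sigma\mu-\mu$, and these shifts are transitive on the degrees. So the module is equivalent to its part of degree $-\omega$ with the action of the $\cL_\lambda$, $\lambda\in\Lambda$. The last assertion follows from the definition of $\cL_\lambda$.
\end{proof}

For the rest of this section let $\hL$ be semisimple and simply connected. Put $\Omega=X^*(Z(\hL))$. The group $\Omega\rtimes\operatorname{Aut}(\hL,\text{pinning})$ acts on the affine Dynkin diagram of the dual group. Let $A$ be the centralizer of $\gamma=\omega\sigma$ in it, and define the $A$-set $\cU$ as in \S\ref{sec:rep}. An element $(\mu,o)\in A$ satisfies \eqref{eq:commute}, so it acts on $\cG$ by $V\mapsto\cL_\mu\otimes o_*V$.

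The set $\Irr_\Lambda(\cU)$ consists of the unipotent supercuspidal representations of the adjoint group with Frobenius $\gamma$. The set $\Irr_\Lambda(\cG)$ consists of its cuspidal unipotent parameters. By \cite{Lu4} and \cite[Theorem~2]{FOS}, they are in a bijection that is equivariant for the characters of $\Lambda$ and for diagram automorphisms. This gives a bijection between the $\Lambda$-orbits in $\cU$ and in $\cG$. Suppose that the orbits of $(J,\upsilon)$ and $v$ correspond. Comparing stabilizers in $\Lambda^\vee$ gives
\begin{equation}\label{eq:radical}
 \Lambda_J=\text{the radical of the multiplier of $v$ on }\Lambda_v .
\end{equation}

\begin{proposition}\label{prop:unip}
The multipliers of the twisted $A$-set $\cG$ are trivial. The bijection of $\Lambda$-orbits lifts to an $A$-equivariant bijection $\cU\to\cG$.
\end{proposition}
\begin{proof}
The element $\gamma$ acts trivially on $\cU$. We check that it also acts trivially on $\cG$. Write $f=gf_0$. Since $f$ centralizes $(f,u)$, the automorphism $\sigma^{-1}$ acts on this point as $g^{-1}$ does. The action of $g$ is therefore an isomorphism of the fibres of $\sigma_*V$ and $V$. It is homogeneous of degree $-\omega$ in $f$, so it defines an isomorphism $\cL_\omega\otimes\sigma_*V\to V$. This construction commutes with automorphisms and tensor products. For $V=\cL_\mu$ it is multiplication of functions. Hence the lifts of $\gamma$ are central in every extension that defines a multiplier.

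Both assertions pass to products, with automorphisms permuting the factors, by tensor induction. So assume that $\sigma$ permutes $d$ simple factors cyclically. After tensoring with some $\cL_\mu$, the class $\omega$ is supported on the first factor. Taking the first component of $(f^d,u)$ identifies $\cG$ with the category for that factor and $\sigma^d$. The same holds for $\cU$. These identifications are equivariant for the stabilizer of the first factor in $A$, which generates $A$ together with $\gamma$. We may thus assume that $\hL$ is simple.

Suppose that $\sigma\ne1$, or that no nontrivial diagram automorphism fixes $\omega$. Then $A=\langle\gamma\rangle\Lambda$ and $A/\langle\gamma\rangle$ is cyclic. The multipliers are trivial, and \eqref{eq:radical} gives $\Lambda_v=\Lambda_J$. This proves the proposition in that case.

It remains to treat $\sigma=1$ with $\omega$ fixed by a diagram involution $o$. In type $A_n$ with $n\geq2$ both sets are empty, because cuspidal objects exist only when $\omega$ generates $\Omega$. In type $E_6$ we have $\omega=0$ and $A=S_3$, whose subgroups have no nontrivial multipliers. The $\Omega$-orbits in $\cU$ have three elements and are stable under $o$. The same then holds in $\cG$, and any two such orbits are isomorphic $A$-sets.

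In type $D_n$ we may assume $\omega\in\{0,\eta\}$, where $\eta$ is the class of the vector representation $V$. An object $v$ is then given by a parameter $(f,u)$ and a representation $\rho$ of its centralizer $S$ in $\SO(V)$. Lift $f$ to $\SO(V)$. Its eigenvalues are $\pm1$, and its eigenspaces $V_\pm$ have even dimension. By the classification of cuspidal pairs \cite{Lu2}, $V_\pm$ is the sum of the $\SL_2$-modules of dimensions $1,3,\dots,2r_\pm-1$.

Let $B$ be the group of sign changes of these summands, and put $B_1=B\cap\SO(V)$. There are at most two cuspidal characters of $B_1$. They take the value $-1$ on the product of two consecutive sign changes in $V_+$ or in $V_-$, and they differ by $\det|_{V_-}$. The bundle $\cL_\eta$ is trivialized by the lift of $f$. The half-spin bundles restrict to the character $\det|_{V_-}$ of $B_1$. The automorphism $o$ is realized by any reflection in $B$. There are three cases.
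\begin{enumerate}[leftmargin=*]
\item One eigenspace is zero. Then $f=1$ in the adjoint group, and its lift $1$ trivializes all $\cL_\lambda$ compatibly with $o$. The character $\rho$ extends to $B$. So $A_v=\Omega\rtimes\langle o\rangle$, with trivial multiplier.
\item Both are nonzero and $r_+\ne r_-$. Then $S=B_1$, and the half-spin classes move $\rho$. The group $B$ fixes the lift of $f$, and $\rho$ extends to $B$. So $A_v=\langle\eta,o\rangle$, with trivial multiplier.
\item We have $r_+=r_-$. Then $n$ is even, and $S$ is generated by $B_1$ and an element exchanging $V_\pm$. That element fixes both cuspidal characters. So there are four objects, and $\Omega$ permutes them simply transitively. Write $\mathrm{Out}$ for the image of $A$ in the group of diagram automorphisms. Since $H^1(\mathrm{Out},\Omega)=0$, this orbit is $A/\mathrm{Out}$. The group $\mathrm{Out}$ is $\Z/2$ or $S_3$, so the multiplier is trivial.
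\end{enumerate}
For $D_4$ only the third case occurs, which accounts for triality.

On the other side, $\upsilon$ is determined by $J$, and $J$ is the complement of an $\omega$-orbit of nodes. If this orbit is one special node, then $J$ has stabilizer conjugate to $\mathrm{Out}$. Otherwise it is stable under $\eta$ and $o$, and the stabilizer is $\Lambda_J\rtimes\langle o\rangle$. By \eqref{eq:radical}, corresponding orbits have the same stabilizers.
\end{proof}

\section{The multiplier on the parameter side}\label{sec:gal}
Return to the setting of \S\ref{sec:rep}, and fix an elliptic pair $(\theta,\gamma)$. A generic vector of $\fa$ extends the positive system of $\Psi$ to a $\bar\gamma$-stable positive system of $\Phi_\theta$. Choose a pinning of $\hH$ for it. There is a tame parameter $\varphi_0$ with $\varphi_0(\tau)=s\tau$ such that $f_0=\varphi_0(\Fr)$ preserves this pinning. The element $f_0$ lies over $\bar\gamma^{-1}$ and is unique up to $Z(\hH)$.

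\subsection{Pinned twists}
Let $\fX_\theta\subset\fX$ be the stabilizer of the $W_0$-orbit of $\theta$. A \emph{pinned twist} is a pair $\varepsilon=(g,\chi)$ with the following properties. The element $g\in\hG$ preserves the pinning of $\hH$, the element $\chi$ is a tame cocycle in $Z(\hG)$, and $\varepsilon\varphi_0=\chi\cdot g\varphi_0g^{-1}$ agrees with $\varphi_0$ on inertia. Every class in $\fX_\theta$ comes from a pinned twist. We have
\[
 (\varepsilon\varphi_0)(\Fr)=d(\varepsilon)f_0,\qquad d(\varepsilon)\in Z(\hH).
\]

\begin{lemma}\label{lem:twists}
For a suitable $f_0$ there is an abelian group $\mathcal E$ of pinned twists with the following properties. Its elements fix $\varphi_0$. Their characters $\chi$ satisfy $\langle\chi,\cdot\,\rangle=1$, and together with $\fX_{\rm wr}$ they generate $\fX_\theta$.
\end{lemma}
\begin{proof}
Restriction to inertia embeds $\fX_\theta/\fX_{\rm wr}$ in the Frobenius invariants of $Z(\hG_\ssc)_\tau$. So this quotient is cyclic, unless $G^*$ is split of type $D_{2m}$ and it is a Klein four-group.

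\emph{The cyclic case.} Choose a generator $\chi$. After multiplying it by an element of $\fX_{\rm wr}$, we have $\langle\chi,\cdot\,\rangle=1$. Lift it to a pinned twist $\varepsilon=(g,\chi)$, and let $a\in W_0$ be the image of $g$. Changing $g$ and $f_0$ by elements of $Z(\hH)$ changes $d(\varepsilon)$ by an arbitrary element of $Z(\hH)^{1-\sigma}Z(\hH)^{1-a}$. It is therefore enough to show that $\lambda(d(\varepsilon))=1$ for every character $\lambda$ of $Z(\hH)$ fixed by $\sigma$ and $a$. We can then take $\mathcal E=\langle\varepsilon\rangle$.

Let $\lambda_0\in X$ be the unique dominant minuscule weight of $\hH$ that restricts to $\lambda$. It is fixed by $\bar\gamma$ and $a$. Choose lifts $n_a\in\hG^\tau$ of $a$ and $n\in\hG^\tau\Fr$ of $\bar\gamma^{-1}$. The representation of $\hG^\tau$ with extremal weight $\lambda_0$ extends to $\hG^\tau\rtimes\langle\Fr\rangle$. Both lifts preserve its line of weight $\lambda_0$. Hence $\lambda_0([n_a,n])=1$.

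Let $S\subset G^*$ be the maximally unramified torus with Frobenius $\bar\gamma$. The assignments $\tau\mapsto\tau$ and $\Fr\mapsto n$ define an $L$-embedding of ${}^LS$. The parameter $\varphi_0$ factors through it and gives a character $\theta^+$ of $S(F)$ that extends $\theta$. Write $g\in\hT n_a$, and compare the two expressions for $\varepsilon\varphi_0$ in $H^1(W_F,\widehat S)$. Evaluating at $y\in S(F)$ with Kottwitz invariant $\lambda_0$ gives
\[
 \lambda(d(\varepsilon))=\lambda_0([n_a,n])\,\frac{(\chi\cdot a\theta^+)(y)}{\theta^+(y)}
 =\frac{(\chi\cdot a\theta^+)(y)}{\theta^+(y)} .
\]

We compute this ratio with Proposition~\ref{prop:rep}. Apply it to $G^*$, to the centralizer of the split part of $S$, and to the elliptic pair $(\theta,\bar\gamma)$. For this pair $\Psi$ is empty, $\cU$ is a point, and $\Lambda=S(F)/S(F)_0$. The corresponding representations are the regular supercuspidal representations $\pi(S,\theta^+)$, indexed by the extensions $\theta^+$ of $\theta$ \cite[\S3.4]{K1}. The element $(a,\chi)\in\cN$ sends $\pi(S,\theta^+)$ to $\pi(S,\chi\cdot a\theta^+)$. It commutes with $\lambda_0$, and their commutator in the extension defined by $h$ is $\langle\chi,\lambda_0\rangle=1$. So it does not change the action of $\lambda_0$. The ratio is therefore $1$.

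\emph{The Klein case.} All choices of $s$ and of the pinning are conjugate. So we may write the image of $s$ in $\hG_\ad$ as $\exp(2\pi ix)$, with $x$ in the closed base alcove of $\hG$. The point $x$ is fixed by the Klein group $\Omega^\vee$ of symmetries of this alcove. Use the matrices from the proof of Lemma~\ref{lem:pinned}, over $\C$ and with $\varpi=1$. The $e_i$ whose affine roots vanish at $x$ form a pinning of $\hH$. Let $\widehat A\subset\hG_\ssc$ be the preimage of the group generated by $g_1$ and $g_2$. It is abelian, preserves this pinning, and centralizes $s$ modulo the center.

Let $y_0$ be the middle vertex of the alcove. It is fixed by $\Omega^\vee$, and $2y_0$ is a cocharacter of $\hG_\ad$. Since $q$ is odd, the point $x'=y_0+q(x-y_0)$ represents $s^q$. It is also fixed by $\Omega^\vee$. As $s^q$ is conjugate to $s$, we have $x'=wx$ for some $w$ in the affine Weyl group. The shortest such $w$ is unique, so it commutes with $\Omega^\vee$. Its Tits lift $n$ for the $e_i$ then commutes with $\widehat A$.

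We have $nsn^{-1}=zs^q$ with $z$ central, and $zs^q$ is conjugate to $s^q$. So after multiplying $n$ by an element of $\widehat A$ we have $z=1$. Now $n$ carries the pinning of $\hH$ to another $\widehat A$-stable pinning. The two Borel subgroups differ by an $\widehat A$-fixed element of $W(\hH)$, whose Tits lift commutes with $\widehat A$. Two stable pinnings for the same Borel differ by an element of the connected group $(\hT_{\hH_\ad})^{\widehat A}$, which lifts to an $\widehat A$-fixed element of $\hT$. After these corrections $f_0=n^{-1}\Fr$ preserves the pinning and commutes with $\widehat A$.

For $g\in\widehat A$, define $\chi(\tau)=[s,g]$ and $\chi(\Fr)=1$. The pairs $(g,\chi)$ form an abelian group of pinned twists fixing $\varphi_0$. The cocycle $\chi$ has values in $Z(\hG_\ssc)$, so its character is trivial on $Z(F)G_\der(F)$. It is trivial on every $\lambda(\varpi)$ because $\chi(\Fr)=1$. Lemma~\ref{lem:pinned} gives $\langle\chi,\cdot\,\rangle=1$.
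\end{proof}

\subsection{The twisted set of cuspidal parameters}
Define $\cG$ from $\hL$, $f_0$ and $\omega$ as in \S\ref{sec:unip}. The group $\cN$ acts on it through its image in $A$.

\begin{proposition}\label{prop:gal}
As a twisted $W(M)\times\fX$-set, the tame part of $\Cusp^\vee(M)$ is the disjoint union, over the orbits of elliptic pairs, of the sets induced from $\Irr_\Lambda(\cG(h))$. Unramified twists act as in Proposition~\ref{prop:rep}.
\end{proposition}
\begin{proof}
We have $\hM=\hM_cZ(\hG)$. Using $b$, we identify the objects of $\Cusp^\vee(M)$ with $\hM$-equivariant bundles on orbits of parameters. The group $Z(\hG)^{W_F}$ acts on them by $-b$, and the connected stabilizer in $\hG_\der$ acts trivially.

A tame parameter is conjugate to one with $\varphi(\tau)=s\tau$. For fixed $s$, the classes of such parameters are the $\hL$-orbits in $\widetilde Y$. Discreteness gives the ellipticity condition. The group $Z(\hL)^\sigma$ acts by a character $-\omega$, and the two conditions above say that $\omega$ maps to $b_M$. So the objects are sorted by classes of elliptic pairs. For each pair they form $\Irr_\Lambda(\cG)$, by Lemma~\ref{lem:fourier}. An unramified twist is a translation by an element of $Z(\hM)^\tau$. This proves the last assertion.

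It remains to compute the action of $\cN$. Regard $Z(\hG)^\tau$ as a group of unramified cocycles, and put $\fX'=\mathcal E\times Z(\hG)^\tau$. This is an abelian group of pinned twists, and it maps onto $\fX_\theta$. For $\varepsilon=(g,\chi)\in\fX'$, Lemma~\ref{lem:twists} gives
\begin{equation}\label{eq:defect}
 d(\varepsilon)\in Z(\hG)^\tau,\qquad \langle\chi,\mu\rangle=\mu(d(\varepsilon)).
\end{equation}

Given $(\mu,\bar w,\chi)\in\cN$, choose $\varepsilon=(g,\chi)\in\fX'$ over $\chi$. Then $\bar w=va$, where $a$ is the image of $g$ and $v\in W(\hH)^\sigma$. Let $n_v\in\hH$ be the Tits lift of $v$. It commutes with $f_0$. The map $\varphi\mapsto\chi\cdot(n_vg)\varphi(n_vg)^{-1}$ preserves $\widetilde Y$. It acts on $\hL$ by the pinned automorphism $\bar w$, and it sends $f_0$ to $d(\varepsilon)f_0$.

Under Lemma~\ref{lem:fourier}, the action of $(\bar w,\chi)$ is induced by direct image under this map followed by $\cL_\mu\otimes{}$. This is the functor on $\cG$ defined in \S\ref{sec:unip}. The composition isomorphisms differ from those of \S\ref{sec:unip} by three scalars.

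First, the translation by $d(\varepsilon_1)$ acts on $\cL_{\mu_2}$. As in Lemma~\ref{lem:fourier}, it contributes $\mu_2(d(\varepsilon_1))$. By \eqref{eq:defect} this is $h$.

Second, the Tits lifts multiply as in \eqref{eq:tits}, with roots of $\hH$ in place of affine roots. Group these roots by the hyperplanes $\fh$ that they cut out in $\fa$. Each group gives an element $z_\fh\in Z(\hL)^\sigma$ of order at most two, which acts on $\cG$ by $\omega(z_\fh)$. By \eqref{eq:commute}, the restriction of $\omega$ to $Z(\hL)^\sigma$ is $\cN$-invariant. Lemma~\ref{lem:sqrt} shows that this scalar is a coboundary.

Third, an element of the kernel of $\fX'\to\fX_\theta$ acts on parameters as conjugation by an element of $Z(\hH)$. Its action on $\cG$ is trivialized by a scalar, obtained from $\omega$ and $b$. These scalars form a character of the kernel. The character extends to the abelian group $\fX'$, so it also contributes a coboundary.
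\end{proof}

\part{Comparison of the two sides}

\section{Comparison for a simple group}\label{sec:simple}
The multipliers now agree. We still have to choose the equivalence so that it preserves markings.

\begin{proposition}\label{prop:simple}
Let $G$ be as in \S\ref{sec:rep}. There is an equivalence of twisted $W(M)\times\fX$-sets from the depth-zero part of $\Cusp(M)$ to the tame part of $\Cusp^\vee(M)$. As an $\fX$-equivariant functor it commutes with unramified twists. It preserves markings and central characters on $Z(F)$.
\end{proposition}
\begin{proof}
Fix an elliptic pair. Proposition~\ref{prop:unip} gives an $\cN$-equivariant equivalence $\beta:\cU(h)\to\cG(h)$. By Propositions~\ref{prop:rep} and~\ref{prop:gal}, it induces an equivalence with the first two properties. So does any modification of $\beta$ by characters of stabilizers.

Fix $(J,\upsilon)\in\cU$, with image $v$. Let $B\subset\Lambda$ be the finite group of elements lying in the Weyl group of $\sK$. It is normal in $\cN_{J,\upsilon}$ and corresponds to the triples $(1,1,\tilde\chi)$. The constituents $\varrho$ of $\tilde\varrho$ are thus the objects of $\Irr_B$ over $(J,\upsilon)$. We may modify the equivalence on the orbit of $\varrho$ by any character of its stabilizer $\cN_\varrho\subset\cN_{J,\upsilon}/B$.

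By \S\ref{sec:types}, the central extension of $\cN_\varrho$ has an invariant splitting over $W(J)$, for which the markings are given by \eqref{eq:pattern}. We construct a splitting with the same two properties for $v$.

Let $H$ be the group dual to $\hH$ with Frobenius $\gamma$. The marking of a parameter depends only on $Z_{\hH}(f)^\circ$ and the cuspidal pair in it. It can therefore be computed for the adjoint group of $H$. For that group, the Hecke algebra of the block of $v$ is isomorphic to the unipotent Hecke algebra of $(J,\upsilon)$, compatibly with unramified twists \cite{Lu4}, \cite[\S4]{S2}. Hence there is a $Q$-equivariant structure $t_0$ on $v$ relative to which the markings are given by \eqref{eq:pattern}. It is unique, because $q_0q_1>q_0/q_1$ and the elements $\lambda$ generate $Q$. So it is invariant under $\cN_{J,\upsilon}$.

The stabilizer of $v$ in $(\Z\Phi_\theta/\Z\Psi)^\sigma$ is $Q$. By Lemma~\ref{lem:fourier}, $(v,t_0)$ is thus a cuspidal enhanced parameter for the Levi $\hL/Z(\hH)$ of $\hH_\ad$. Let $f$ be its Frobenius element. Formula \eqref{eq:pattern} shows that $W(J)/Q$ is the relative Weyl group of $Z_{\hH}(f)^\circ$.

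Lusztig's normalized action of that group on the induced perverse sheaf splits its multiplier \cite[Theorem~9.2]{Lu2}. Together with $t_0$, this gives a splitting over $W(J)$. The normalization is preserved by automorphisms of the data. It is also preserved by tensoring with $\cL_\mu$, since the connected centralizer of $f$ in $\hH_\ssc$ acts trivially on the fibre of $\cL_\mu$. The elements of $\cN_{J,\upsilon}$ act by these operations, so the splitting is invariant.

The ratio of the two splittings is a character of $W(J)$ that is invariant under $\cN_\varrho$. The group $\cN_\varrho$ is the semidirect product of $W(J)$ and the stabilizer of a chamber. So the character extends to $\cN_\varrho$. After modifying by this extension, the splittings agree, and so do the markings.

Finally compare the central character of a representation with the character of $Z(F)$ given by its parameter. Both restrict to $\theta$ on $Z(F)_0$. Their ratio is constant on each orbit of $W(M)$, $\fX$ and $\Xnr(M)$. It extends to an element of $\fX_{\rm wr}$, because $Z(F)/Z(F)_0$ embeds in $\pi_1(G)^\sigma_{I_F}$. Twisting by this element on the orbit removes the ratio and keeps the other properties.
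\end{proof}

\section{Reductive groups and positive depth}\label{sec:general}
Let $G$ now be any group as in Theorem~\ref{thm:main}.

\subsection{Restriction}
\begin{proposition}\label{prop:zero}
There is a bijection from the depth-zero part of $\Cusp(M)$ to the tame part of $\Cusp^\vee(M)$ that is equivariant for $W(M)$ and $\Xnr(M)$ and preserves multipliers and markings.
\end{proposition}
\begin{proof}
The group $G_\ssc$ is a product of tame Weil restrictions of absolutely simple groups. Embed each of the latter in a group as in \S\ref{sec:rep}. We obtain $G_\ssc\subset G_1$, where $G_1$ has an induced center $Z_1$. Put $D=G_1/G_\ssc$, and let $\fX$ be the group of depth-zero characters of $D(F)$. Proposition~\ref{prop:simple} holds for $G_1$, by Shapiro's lemma and by taking products.

Put $G'=(G\times Z_1)/Z(G_\ssc)$. Its center $Z'$ is a torus, and
\[
 G'/G=D,\qquad G'=(Z'\times G_1)/Z_1 .
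\]
Let $M_1\subset G_1$ and $M'\subset G'$ be the Levi subgroups corresponding to $M$. Since $Z_1$ is induced, $M'(F)=(Z'(F)\times M_1(F))/Z_1(F)$. So an object of $\Cusp(M')$ is an object of $\Cusp(M_1)$ together with a character of $Z'(F)$ that gives its central character on $Z_1(F)$.

Dually, $\hG'=\widehat Z'\times_{\widehat Z_1}\hG_1$. The group $\widehat Z_1^{W_F}$ is connected, so it is the image of $(\widehat Z')^{W_F}$. It follows that a parameter of $M'$ modulo $Z(\hG')$ is a parameter of $M_1$ modulo $Z(\hG_1)$ together with a compatible class in $H^1(W_F,\widehat Z')$. The enhancements are the same. Since Proposition~\ref{prop:simple} preserves central characters, it holds for $G'$ with the same group $\fX$.

We have $M'(F)/M(F)=D(F)$, because $H^1(F,(M_1)_\der)=1$ and the center of $M_1$ modulo $Z_1$ is induced. All groups are tame. So each depth-zero representation of $M(F)$ lies in a depth-zero representation of $M'(F)$, unique up to $\fX$. By Clifford theory, the depth-zero part of $\Cusp(M)$ is $\Irr_\fX$ of that of $\Cusp(M')$, as a twisted $W(M)$-set.

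On the other side, tame parameters of $M$ lift to tame parameters of $M'$. The map $H^1(W_F,\widehat D)\to H^1(W_F,Z(\hG'))$ is injective, since it has a retraction through $Z(\hG_1)=\widehat D$. Hence the tame parameters of $M'$ modulo $Z(\hG')$ form an $\fX$-torsor over those of $M$ modulo $Z(\hG)$. Equivariant local systems descend along this torsor. So the tame part of $\Cusp^\vee(M)$ is $\Irr_\fX$ of that of $\Cusp^\vee(M')$.

Apply $\Irr_\fX$ to the equivalence for $G'$. The result is an equivalence of twisted $W(M)$-sets. It commutes with $\Xnr(M')$, which maps onto $\Xnr(M)$. Restriction from $M'$ to $M$ does not change the $\mu$-functions, and lifting a parameter does not change $C_\varphi$. So markings are preserved.
\end{proof}

\subsection{Wild parameters}
We use the main result of Dat--Fintzen \cite{DF}. Let $\psi$ be the restriction to $P_F$ of a relevant parameter. Its centralizer $\hG^0$ is a Levi subgroup of $\hG$. Let $X_\psi$ be the character group of $\pi_0(Z(\hG^0)^{W_F}/Z(\hG)^{W_F})$. The rational classes $I$ of embeddings of twisted Levi subgroups $G^0\subset G$ dual to $\hG^0$ form a torsor under $X_\psi$. An element of $X_\psi$ replaces $G^0$ by the corresponding pure inner form.

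The category of smooth representations of $G(F)$ is a product of factors indexed by the pairs $(\psi,I)$. Each factor is equivalent to the depth-zero category of $G^0(F)$. The equivalence sends the representation induced from a depth-zero type to the one induced from the corresponding twisted Kim--Yu type. Thus the Kim--Yu construction gives a bijection from triples
\[
 (\psi,\ I,\ \text{a depth-zero block of }G^0)
\]
to the Bernstein blocks of $G$; see also \cite[\S10]{KY}. A block of $G^0$ with Levi $M^0$ goes to a block with Levi $M=Z_G(A_{M^0})$. By Lemma~\ref{lem:types}(c) their marked orbits are isomorphic.

\begin{proposition}\label{prop:wild}
The blocks of $\Phi_{\rm e}(G)$ with wild restriction $\psi$ are in bijection with the pairs consisting of a class $I$ and a block of tame enhanced parameters of $G^0$. Corresponding blocks have isomorphic marked orbits.
\end{proposition}
\begin{proof}
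Choose a tame $L$-embedding $j:{}^LG^0\to{}^LG$ and a cocycle $\varkappa$ in $Z(\hG^0)$ that extends $\psi$. Then $\varphi^0\mapsto\varphi=\varkappa\cdot j\varphi^0$ is a bijection from tame parameters of $G^0$ to parameters with wild restriction $\psi$. Any element conjugating two of the latter lies in $\hG^0$, where $\varkappa$ is central. So the centralizers of $\varphi$ and $\varphi^0$ agree, as do those of their restrictions to $W_F$. It is shown in \cite[\S\S10--11]{M1} that this identifies cuspidal data, their unramified orbits and their stabilizers. The Levi $\hM$ is the centralizer in $\hG$ of the connected invariant center of $\hM^0$. It remains to sort the enhancements by central character.

Let $\hG^0_c$ be the preimage of $\hG^0$ in $\hG_\ssc$. Let $\mathcal Z\subset Z(\hG^0_c)$ be the preimage of $Z(\hG^0)^{W_F}Z(\hG)$. It is central in $S_\varphi$. An enhancement therefore gives a character $\zeta'$ of $\pi_0(\mathcal Z)$ that extends $\zeta$. This character is constant on a block. Since $\mathcal Z/Z(\hG_\ssc)=Z(\hG^0)^{W_F}/Z(\hG)^{W_F}$, the possible $\zeta'$ form an $X_\psi$-torsor if they exist.

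Fix one class $I$. It exhibits $G$ as an inner twist by a cocycle in the quasi-split form of $G^0/Z(G)$. By Kottwitz duality, this cocycle gives a character of $\pi_0(Z(\hG^0_c)^{W_F})$. The character agrees with $\zeta$ on $Z(\hG_\ssc)^{W_F}$. Its restriction to $Z(\hG^0_\ssc)^{W_F}$ is the Kottwitz character of $G^0$. Extend it and $\zeta$ to a character $\zeta'$ of $\pi_0(\mathcal Z)$. Translating by $X_\psi$ gives a bijection between the classes $I$ and the characters $\zeta'$. Under it, $\zeta'$ always restricts to the Kottwitz character of the corresponding $G^0$.

Extend each $\zeta'$ to $Z(\hG^0_c)$, and let $\zeta^0$ be its restriction to $Z(\hG^0_\ssc)$. Inside $\hG^0_c$ we have
\[
 S_\varphi\,Z(\hG^0_c)=S_{\varphi^0}\,Z(\hG^0_c).
\]
Hence the enhancements of $\varphi$ with character $\zeta'$ correspond to those of $\varphi^0$ with character $\zeta^0$. The same equality holds for Levi subgroups and their normalizers, so multipliers are preserved. The groups $C_\varphi$ and $C_{\varphi^0}$ differ by a central torus, so markings are preserved as well.
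\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each $G^0$ satisfies the hypotheses of the theorem. Apply Proposition~\ref{prop:zero} to it, and use the two descriptions of blocks above. We obtain a bijection between the Bernstein blocks of $G$ and the blocks of $\Phi_{\rm e}(G)$. Corresponding blocks have the same Levi $M$ and isomorphic marked orbits.

Apply Proposition~\ref{prop:blocks} to one orbit for each block, and transport the isomorphism by $W(M)$. This defines $\ell_M$ and the bijection $\pi\mapsto(\varphi_\pi,\rho_\pi)$, with properties (i), (ii), (iv) and (v). The construction preserves $\psi$, and in depth zero it takes $\theta$ to $s\tau$. This is (iii).
\end{proof}

\section{An example}
\begin{example}[Restriction to $\SL_2$ and its inner form]
Let $G=M$ be $\GL_2$ or the multiplicative group of the quaternion algebra. Let $\theta$ be a character of the multiplicative group of the quadratic extension of $k$ such that $\theta^{q-1}$ has order two. Then $\Psi$ is empty, $\pi_1(L)=\Z^2$, and $\sigma$ exchanges the coordinates. The sum $\omega_1+\omega_2$ is even for $\GL_2$ and odd for the quaternion algebra.

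Let $\chi$ be a ramified quadratic character and $\chi'$ the unramified one. By \eqref{eq:commute}, the group $\cN$ contains $(w,\chi)$ with $w=(\omega,\bar w)$, where $\bar w$ is the transposition. It also contains $(1,\chi')$. Their commutator in the extension defined by $h$ is
\[
 \langle\chi',w\rangle=(-1)^{\omega_1+\omega_2}.
\]
So the restriction to the derived group has four distinct constituents for $\GL_2$. For the quaternion algebra it has one constituent, with multiplicity two. On the parameter side $S_\varphi$ is the quaternion group of order eight. It has four irreducible representations with trivial central character, and one of dimension two with nontrivial central character. The formula for $h$ thus recovers the multiplicities found by Labesse and Langlands.
\end{example}

\end{document}
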